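\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\begin{document}
\title[Realizations and the supremum norm]{Transfer function
realizations and the supremum norm on convex Reinhardt domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jury described the unit ball of the universal commutative operator
algebra of a finite-dimensional operator space by transfer function
realizations. We show that over a convex Reinhardt domain, with any
operator space structure, these realizations reach all bounded
polynomials up to a fixed constant only for the disk and the bidisk.
In particular, von Neumann's inequality for three commuting
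contractions fails with every constant: in degree $N$ the constant is
at least of order $\sqrt{\log N}$. Jury's question about the Euclidean
ball also has a negative answer.
\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be $\mathbb C^n$ with a norm $\|\cdot\|$, let $\Omega$ be its
open unit ball, and let $E$ be an operator space structure over $V$.
Duals are taken with respect to the pairing $\sum a_jz_j$. An
$n$-tuple $S$ of Hilbert space operators defines the linear map
$\sigma_S(a)=\sum a_jS_j$. For a scalar or matrix-valued polynomial
$p$, put
\[
\|p\|_{UC(E^*)}=\sup_S\|p(S)\|,
\]
where $S$ runs over the commuting tuples with $\sigma_S$ completely
contractive on $E^*$. Completing the polynomials gives the universal
commutative operator algebra $UC(E^*)$ of Jury \cite{jury}. Its norm
dominates $\|p\|_\infty=\sup_{\Omega}\|p(z)\|$. Three examples
summarize what is known about the reverse inequality.

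1) For $E=MIN(\ell^\infty_n)$ the tuples $S$ are the commuting
contractions, and we get the Agler norm. It equals $\|p\|_\infty$ for
$n\le2$ by the theorems of von Neumann and Ando, but not for $n\ge3$
\cite{var,cd}. Whether the two norms are \emph{equivalent} for
$n\ge3$ is a problem going back to those counterexamples; see
\cite[Chapter 1]{pisier}, \cite[Chapter 5]{paulsen}, and the recent
account of Hartz and Wang \cite{hw}. Dixon's lower bounds \cite{dixon}
concern a fixed degree and a growing number of variables. For fixed
$n\ge3$, Hartz \cite{hartz} proved that the ratio of the norms is
$O((\log N)^{n-2})$ in degree $N$, and that it is bounded on
homogeneous polynomials when $n=3$.

2) For the row space over $\ell^2_n$ we get the multiplier norm of the
Drury--Arveson space, which is not equivalent to $\|p\|_\infty$ when
$n\ge2$ \cite{arv}. A smaller norm comes from the \emph{doubly
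contractive} tuples, those which are both row and column contractions.
Answering a question from \cite{dgk}, Kumar and Mal \cite{km} found
doubly contractive weighted shifts which violate von Neumann's
inequality with constant $1$.

3) For any $V$, the choice $E=MAX(V)$ gives the smallest of these
norms, written $\|p\|_{MIN(\Omega)}$. Jury showed that it differs from
$\|p\|_\infty$ on the tridisk, and asked whether the two agree on the
Euclidean ball \cite[Question 5.3]{jury}.

\vskip.1in
The comparison matters because of the following realization theorem.
It follows work of Agler, Ambrozie and Timotin \cite{at}, and Ball and
Bolotnikov \cite{bb}; see \cite{bmv} for a later noncommutative theory.

\begin{thm}[{Jury \cite[Theorem 1.2]{jury}}]\label{T:jury}
These conditions on an $M_k$-valued polynomial $p$ are equivalent.
\begin{itemize}
\item[{\bf 1)}] \textbf{Agler--Nevanlinna factorization.} For some
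completely contractive $\sigma:E\to B(K)$ and some holomorphic
$F:\Omega\to B(K,\mathbb C^k)$,
\[
I-p(z)p(w)^*=F(z)[I-\sigma(z)\sigma(w)^*]F(w)^*\qquad(z,w\in\Omega).
\]
\item[{\bf 2)}] \textbf{Transfer function realization.} For some
completely contractive $\sigma:E\to B(K)$ and some unitary
$\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ on
$K\oplus\mathbb C^k$,
\[
p(z)=D+C(I-\sigma(z)A)^{-1}\sigma(z)B\qquad(z\in\Omega).
\]
\item[{\bf 3)}] \textbf{von Neumann inequality.} $\|p\|_{UC(E^*)}\le1$.
\end{itemize}
\end{thm}

The classical theorem on the disk has a fourth equivalent condition,
namely $\|p\|_\infty\le1$. Our aim is to decide when that condition can
be added to Theorem~\ref{T:jury}, either exactly or at the cost of a
constant. Call the norm of $V$ \emph{absolute} if it depends only on
$|z_1|,\dots,|z_n|$. The corresponding balls are the bounded convex
Reinhardt domains. For these we have a complete answer, proved in
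Section~\ref{S:main}.

\begin{thm}\label{T:main}
Suppose the norm of $V$ is absolute, and let $E$ be any operator space
structure over $V$. The following are equivalent.
\begin{itemize}
\item[{\bf a)}] \textbf{Exact realization.} A matrix-valued polynomial
satisfies 1)--3) if and only if $\|p\|_\infty\le1$.
\item[{\bf b)}] \textbf{Realization up to a constant.} For some $c>0$,
all scalar polynomials with $\|p\|_\infty\le c$ satisfy 1)--3).
\item[{\bf c)}] \textbf{Uniform algebra.} $UC(E^*)$ is isomorphic as a
Banach algebra to a uniform algebra.
\item[{\bf d)}] \textbf{Disk or bidisk.} $\Omega$ is a disk or a
product of two disks.
\end{itemize}
\end{thm}

So the problem in the first example and the question in the third both
have negative answers. On the polydisk the proof is quantitative. Let
$C_E(N)$ be the supremum of $\|p\|_{UC(E^*)}/\|p\|_\infty$ over nonzero
scalar polynomials of degree at most $N$. Thus $1/C_E(N)$ is the best
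constant $c$ in b) for that degree.

\begin{thm}\label{T:growth}
For each $n\ge3$ there are $a_n,b_n>0$ such that, for every operator
space structure $E$ over $\ell^\infty_n$ and all $N\ge2$,
\[
a_n(\log N)^{\lfloor n/3\rfloor/2}\le C_E(N)\le b_n(\log N)^{n-2}.
\]
\end{thm}

The upper bound is Hartz's \cite[Proposition 3.1]{hartz}; our
contribution is the lower bound. We do not determine the exact
exponent. For norms which are not absolute, Section~\ref{S:further}
shows that b) fails generically when $n\ge3$, but we have no full
classification.

Two separate constructions are needed. On the tridisk we use operators
of Foguel--Hankel type (see \cite[Chapter 10]{paulsen}). The closest
precedent is \cite{hartz}, where such operators, built on the
unweighted shift, give logarithmic lower bounds for polynomials with
operator coefficients. Those tuples are shown there to satisfy the
scalar inequality up to a constant. Hankel operators are also central
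in \cite{hw}. What is new here is a two-variable weight whose dyadic
scales run in opposite directions in the two variables. On domains
other than polydisks we build weighted shifts by iteration. That
argument borrows the Phragm\'en--Lindel\"of proof of Hardy's
uncertainty principle \cite{hardy}, and the method of successive
corrections used to construct inner functions on the ball
\cite{aleks,low}.

\section{Preliminaries}\label{S:prelim}
\subsection{Operator spaces and admissible tuples}
Call an $n$-tuple $S$, commuting or not, \emph{admissible} if
\begin{equation}\label{E:adm}
\Big\|\sum A_j\otimes S_j\Big\|\le\sup_{z\in\Omega}\Big\|\sum z_jA_j\Big\|
\end{equation}
for all matrices $A_1,\dots,A_n$ of a common size. This says that
$\sigma_S$ is completely contractive on $MIN(V^*)$, and hence on every
operator space over $V^*$. The norm $\|p\|_{MIN(\Omega)}$ is the
supremum of $\|p(S)\|$ over commuting admissible $S$, so for every $E$
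\begin{equation}\label{E:order}
\|p\|_\infty\le\|p\|_{MIN(\Omega)}\le\|p\|_{UC(E^*)}.
\end{equation}
Let $\mathcal C(V)$ be the supremum of
$\|p\|_{MIN(\Omega)}/\|p\|_\infty$ over nonzero scalar polynomials. If
$\mathcal C(V)=\infty$, then b) fails for all $E$ at once.

\begin{lem}\label{L:basic}
\textup{(i)} Commuting normal tuples with joint spectrum in
$\overline\Omega$ are admissible. Admissibility is preserved by convex
combinations, and by passing from $(S_j)$ to $(BS_jA)$ with $A,B$
contractions.

\textup{(ii)} If $V'$ is the range of a contractive projection on $V$,
then $\mathcal C(V)\ge\mathcal C(V')$.
\end{lem}
\begin{proof}
Part (i) follows from (\ref{E:adm}) and the spectral theorem. For (ii),
let $\iota:V'\to V$ be the inclusion and $\pi:V\to V'$ the projection.
By (\ref{E:adm}), $\iota$ carries tuples admissible for $V'$ to tuples
admissible for $V$. Moreover $(p\circ\pi)(\iota S)=p(S)$ and
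$\|p\circ\pi\|_\infty=\|p\|_\infty$.
\end{proof}

The next lemma converts commuting contractions into tuples admissible
for the polydisk. The averaging in its last assertion is familiar from
the dilation theory of matrix convex sets \cite{ddss}.

\begin{lem}\label{L:corner}
Given $n$ and $\tau\ge1$, the following holds for all large integers
$d$. Let $T$ be an $n$-tuple of commuting contractions and $p$ a scalar
polynomial with $\deg p\le d$ and $\|p\|_{\mathbb D^n}\le1$. Then there
are commuting contractions $R_1,\dots,R_n$ and a polynomial $q$ of
degree at most $d^3$ such that, with $S_j=I+\tau^{-1}(R_j-I)$,
\[
\|q\|_{\mathbb D^n}\le7,\qquad \|q(S)\|\ge\|p(T)\|-1.
\]
If $\tau=n$, then $S$ is admissible for $\ell^\infty_n$.
\end{lem}
\begin{proof}
Put $s=1-\frac1{2d}$, $r=1-\frac1{2\tau d}$,
$\psi(z)=\frac{z+r}{1+rz}$ and $S_j=\psi(sT_j)$. For $|z|\le s$,
\[
\operatorname{Re}\frac1{1-\psi(z)}
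=\frac1{1-r}\Big(\operatorname{Re}\frac{1+r}{1-z}-r\Big)
\ge\frac{1-rs}{(1-r)(1+s)}\ge\frac{1-s}{2(1-r)}=\frac\tau2 .
\]
Equivalently, $|1-\tau(1-\psi(z))|\le1$. By von Neumann's inequality,
$R_j=I-\tau(I-S_j)$ is a contraction.

Let $g(z)=p(\psi^{-1}(z_1)/s,\dots,\psi^{-1}(z_n)/s)$, so that
$g(S)=p(T)$. Put $\eta=(1-r)/(4d)=1/(8\tau d^2)$. For $|z|\le1+\eta$,
\[
|\psi^{-1}(z)|\le\frac{1-r+\eta}{1-r-r\eta}\le1+\frac1d .
\]
For $t\ge1$ we have $|p|\le t^d$ on $t\overline{\mathbb D}{}^n$. Hence
$|g|\le(1+1/d)^ds^{-d}\le2e$ on $(1+\eta)\overline{\mathbb D}{}^n$, and
the Taylor coefficients satisfy $|g_\alpha|\le2e(1+\eta)^{-|\alpha|}$.
Consequently
\[
\sum_{|\alpha|>d^3}|g_\alpha|
\le2e(1+\eta)^{-d^3/2}\big(1-(1+\eta)^{-1/2}\big)^{-n}\le1
\]
for large $d$. Take $q$ to be the Taylor polynomial of $g$ of degree
$d^3$.

If $\tau=n$, then $S$ is the average of the $n$ tuples
$(I,\dots,R_j,\dots,I)$. Dilating $R_j$ to a unitary exhibits the $j$th
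of them as a compression of commuting unitaries, so
Lemma~\ref{L:basic} applies.
\end{proof}

\subsection{Weighted shifts defined by measures}
Suppose the norm is absolute. A \emph{chain} is a sequence
$\lambda=(\lambda_k)_{k\ge0}$ of finite positive
$\mathbb T^n$-invariant measures on $\overline\Omega$ such that
$\lambda_0$ has mass $1$ and
\begin{equation}\label{E:chain}
0<\int|z^\alpha|^2\,d\lambda_{k+1}\le\int|z^\alpha|^2\,d\lambda_k
\qquad\text{whenever }|\alpha|=k.
\end{equation}
It defines a Hilbert norm on scalar polynomials by
\[
\Big\|\sum p_\alpha z^\alpha\Big\|_\lambda^2
=\sum|p_\alpha|^2\int|z^\alpha|^2\,d\lambda_{|\alpha|}.
\]

\begin{lem}\label{L:chain}
Multiplication by $z_1,\dots,z_n$ is an admissible tuple $S$ on the
completion $\mathcal H$ in this norm. In particular
$\|p\|_{MIN(\Omega)}\ge\|p\|_\lambda$.
\end{lem}
\begin{proof}
Monomials are orthogonal in each $L^2(\lambda_k)$. Thus
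$\mathcal H=\bigoplus\mathcal H_k$, where
$\mathcal H_k\subset L^2(\lambda_k)$ consists of the homogeneous
polynomials of degree $k$. Let $A$ be the direct sum of the natural
maps $\mathcal H_k\to L^2(\lambda_{k+1})$; it is a contraction by
(\ref{E:chain}). Let $B$ be the direct sum of the orthogonal
projections $L^2(\lambda_{k+1})\to\mathcal H_{k+1}$, and let $N_j$ be
multiplication by $z_j$ on $\bigoplus L^2(\lambda_{k+1})$. Then
$S_j=BN_jA$, so $S$ is admissible by Lemma~\ref{L:basic}. Finally
$p(S)1=p$ and $\|1\|_\lambda=1$.
\end{proof}

\subsection{Positive exponential sums}
\begin{lem}\label{L:exp}
For each $\epsilon>0$ there are a finite set $Y\subset\mathbb R$
containing $0$ and real numbers $\beta_y$, $y\in Y$, such that
$\Phi(a)=\sum\beta_ye^{2ay}$ is nonnegative on $\mathbb R$ and
\begin{equation}\label{E:beta}
\beta_0>\frac12,\qquad\sum_{\beta_y<0}|\beta_y|<\epsilon,\qquad
\sum_y\beta_ye^{y^2}<\epsilon .
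\end{equation}
\end{lem}
\begin{proof}
We work in the real Hilbert space $L^2(\pi^{-1/2}e^{-a^2}da)$. The
functions $e_y(a)=e^{2ay}$ satisfy $\langle e_y,1\rangle=e^{y^2}$ and
$\|e_y\|=e^{2y^2}$. Fix $\eta>0$ with
$2\eta+\eta^2<\min(\epsilon,1/2)$, and let $\mathcal K$ be the
symmetric convex set of finite sums $\sum b_ye_y$ with
$\sum|b_y|\le\eta$. We show that $\mathcal K$ is dense.

If it is not, the Hahn--Banach theorem gives $g\ne0$ such that
$U(y)=\langle g,e_y\rangle$ is bounded on $\mathbb R$. The defining
integral extends $U$ to an entire function with
$|U(s+it)|\le\|g\|e^{2s^2}$. Let $C=\max(\|g\|,\sup_{\mathbb R}|U|)$
and $c>0$. The function $U(y)e^{icy^2}$ has order at most $2$, and is
bounded by $C$ on the positive real axis and on the ray $t=s/c$,
$s\ge0$. These rays enclose an angle smaller than $\pi/2$, so the bound
holds between them by the Phragm\'en--Lindel\"of principle. Letting
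$c\to0$ gives $|U|\le C$ in the first quadrant, and the other quadrants
follow by reflection. Hence $U$ is constant. But $t\mapsto U(it)$ is,
up to scaling, the Fourier transform of the integrable function
$g(a)e^{-a^2}$. The constant is therefore zero, and so $g=0$, a
contradiction.

Now choose $b\in\mathcal K$ with $\|1-b\|^2<\epsilon$ and put
$\Phi=(1-b)^2$. The coefficients of $\Phi-1$ have absolute sum at most
$2\eta+\eta^2$, and
$\sum\beta_ye^{y^2}=\langle\Phi,1\rangle=\|1-b\|^2$.
\end{proof}

\section{Main Theorem}\label{S:main}
We first dispose of the easy implications in Theorem~\ref{T:main}. The
remaining one, that b) implies d), is split into two cases.

\subsection{d implies a, a implies b, and b is equivalent to c}
\begin{proof}
Under d) we may rescale so that $\Omega$ is $\mathbb D$ or
$\mathbb D^2$. If $\sigma_S$ is contractive on $V^*$, then each $S_j$
is a contraction. The dilation theorems of Sz.-Nagy and Ando give
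$\|p(S)\|\le\|p\|_\infty$ for matrix-valued $p$, and a) follows from
(\ref{E:order}) and Theorem~\ref{T:jury}. Clearly a) implies b).

Under b), the norm of $UC(E^*)$ is equivalent to the supremum norm,
which gives c). Under c), that norm is bounded by a multiple of the
spectral radius. A character of $UC(E^*)$ acts on polynomials as
evaluation at some $\zeta\in\mathbb C^n$. Being contractive, it
satisfies $|\sum a_j\zeta_j|\le\|a\|_{V^*}$ for all $a$, so
$\zeta\in\overline\Omega$. The spectral radius of $p$ is thus at most
$\|p\|_\infty$, and b) follows.
\end{proof}

\subsection{b implies d: polydisks}
\begin{prop}\label{P:tridisk}
For every $M\ge1$ there are a polynomial $p_M$ in three variables, of
degree less than $2^M$, and commuting contractive matrices
$T_1,T_2,T_3$, of size less than $2\cdot4^M$, such that
\[
\|p_M\|_{\mathbb D^3}\le8,\qquad\|p_M(T)\|\ge\tfrac12\sqrt M .
\]
\end{prop}
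\begin{proof}
For $1\le m\le M$ put $L_m=2^{m-1}$, $J_m=2^m-2$ and
$K_m=2^{M+1-m}-2$. Define
\[
u_m=\frac{z_1-z_2}{L_m}\Big(\sum_{i=0}^{L_m-1}z_1^iz_2^{L_m-1-i}\Big)^2,
\qquad p_M=\sum_{m=1}^Mu_m(z_1,z_2)\,z_3^{K_m}.
\]
The $m$th term has degree $2^m+2^{M+1-m}-3<2^M$. On the closed bidisk,
with $t=|z_1-z_2|>0$, the inner sum has modulus at most
$\min(L_m,2/t)$. Hence $|u_m|\le\min(L_mt,4/(L_mt))$. The terms with
$L_mt\le2$ and those with $L_mt>2$ are each dominated by a geometric
series of sum $4$, so $\|p_M\|_{\mathbb D^3}\le8$.

We turn to the operators. The integer intervals $[K_m/2,K_m]$ partition
$\{0,\dots,2^M-2\}$. Let $m(k)$ be the index of the interval containing
$k$; it is a nonincreasing function of $k$. For $j\ge0$ let
$\chi_m(j)=2^{-m}$ if $j<2^m$ and $\chi_m(j)=0$ otherwise, and put
\[
\chi=\frac1M\sum_{m=1}^M\chi_m,\qquad
\delta(j,k)=\chi_{m(k)}(j)+\chi(j),\qquad
\rho(j,k)=\sum_{i\ge j}\delta(i,k).
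\]
Explicitly,
\[
\rho(j,k)=(1-j2^{-m(k)})_++\frac1M\sum_{m=1}^M(1-j2^{-m})_+ .
\]
So $\rho$ is positive for $j<2^M$, vanishes for $j=2^M$, is
nonincreasing in $k$, and $\rho(0,0)=2$. On the algebra
$H=\mathbb C[z,w]/(z^{2^M},w^{2^M-1})$ define, for
$f=\sum f_{j,k}z^jw^k$,
\[
\|f\|^2=\sum\rho(j,k)|f_{j,k}|^2,\qquad
\|f\|_\delta^2=\sum\delta(j,k)|f_{j,k}|^2 .
\]
The first of these makes $H$ a Hilbert space, and
\begin{equation}\label{E:defect}
\|zf\|^2+\|f\|_\delta^2=\|f\|^2,\qquad\|wf\|\le\|f\|,\qquad\|1\|^2=2.
\end{equation}
Consider the linear functional
\[
\Lambda(f)=\frac1{\sqrt M}\sum_{m=1}^M2^{-m}f_{J_m,K_m}.
\]

\emph{Claim:} $|\Lambda(fg)|\le\|f\|_\delta\|g\|_\delta$ for all
$f,g\in H$.

Let $H'$ be the dual Hilbert space of $H$. On $H\oplus H'$ define
\begin{gather*}
Z(f,\varphi)=(zf,\varphi(z\,\cdot)),\qquad
W(f,\varphi)=(wf,\varphi(w\,\cdot)),\\
X(f,\varphi)=(0,\Lambda(f\,\cdot)).
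\end{gather*}
These operators commute, and $X^2=0$. Put
\[
T_1=Z+X,\qquad T_2=Z-X,\qquad T_3=W.
\]
By (\ref{E:defect}), $W$ is a contraction. By the Claim and
(\ref{E:defect}),
\[
|\varphi(zg)\pm\Lambda(fg)|
\le\|\varphi\|\|zg\|+\|f\|_\delta\|g\|_\delta
\le(\|\varphi\|^2+\|f\|_\delta^2)^{1/2}\|g\|
\]
for all $g\in H$. It follows that
\[
\|(Z\pm X)(f,\varphi)\|^2\le\|zf\|^2+\|\varphi\|^2+\|f\|_\delta^2
=\|(f,\varphi)\|^2,
\]
so $T_1$ and $T_2$ are contractions too.

Since $T_1-T_2=2X$ and $X^2=0$,
\[
u_m(T_1,T_2)=\frac{2X}{L_m}\big(L_mZ^{L_m-1}\big)^2=2^mXZ^{J_m}.
\]
Thus $p_M(T)(1,0)=(0,\Lambda(h\,\cdot))$, where
$h=\sum2^mz^{J_m}w^{K_m}$. Evaluating this functional at $1$ gives
\[
\|p_M(T)\|\ge\frac{\Lambda(h)}{\|1\|^2}=\frac{\sqrt M}2 .
\]

\emph{Proof of Claim:} Write $\|f\|_\delta^2=a(f)^2+b(f)^2$, where
\[
a(f)^2=\sum\chi_{m(k)}(j)|f_{j,k}|^2,\qquad
b(f)^2=\sum\chi(j)|f_{j,k}|^2 .
\]
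We have
\[
|\Lambda(fg)|\le\sum_{m=1}^M\ \sum_{\substack{j+j'=J_m\\k+k'=K_m}}
\frac{2^{-m}}{\sqrt M}\,|f_{j,k}|\,|g_{j',k'}|,
\]
and $j,j'<2^m$ in every term. Consider the terms with $k\ge k'$. In
these $K_m/2\le k\le K_m$, so $m=m(k)$. Hence each pair $(j,k)$ occurs
at most once among them, while each pair $(j',k')$ occurs at most once
for each $m$. By the Cauchy--Schwarz inequality their sum is at most
\[
\Big(\sum2^{-m}|f_{j,k}|^2\Big)^{1/2}
\Big(\sum\frac{2^{-m}}M|g_{j',k'}|^2\Big)^{1/2}\le a(f)\,b(g).
\]
By symmetry the other terms contribute at most $b(f)a(g)$. Finally
$a(f)b(g)+b(f)a(g)\le\|f\|_\delta\|g\|_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:growth}]
Let $l=\lfloor n/3\rfloor$, and let $p$ be the product of $l$ copies of
$p_M/8$ in disjoint triples of variables. Let the $i$th triple of
operators be that of Proposition~\ref{P:tridisk}, acting on the $i$th
factor of an $l$-fold tensor product, and let any remaining operators
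be zero. Then $\|p\|_\infty\le1$, $\deg p\le d:=l2^M$, and
$\|p(T)\|\ge(\sqrt M/16)^l$. Lemma~\ref{L:corner} with $\tau=n$ gives
\[
C_E(l^38^M)\ge\tfrac17\big((\sqrt M/16)^l-1\big)
\]
for all large $M$ and all $E$. Since $C_E$ is nondecreasing and at
least $1$, the lower bound follows. The tuples defining
$\|p\|_{UC(E^*)}$ are commuting contractions, so the upper bound is
contained in Hartz's estimate for the Agler norm.
\end{proof}

After rescaling the coordinates, this shows that b) fails on every
product of three or more disks.

\subsection{b implies d: all other domains}
The next proposition completes the proof of Theorem~\ref{T:main}.

\begin{prop}\label{P:curved}
If the norm of $V$ is absolute and $\Omega$ is not a product of disks,
then $\mathcal C(V)=\infty$.
\end{prop}
\begin{proof}
Rescale so that the standard basis vectors have norm $1$, and recall
that an absolute norm is nondecreasing in each $|z_j|$. Choose a
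minimal set of coordinates on whose span the norm differs from
$\max|z_j|$. By Lemma~\ref{L:basic}(ii) we may replace $V$ by that
span. Then $n\ge2$, $\|(1,\dots,1)\|>1$, and
\begin{equation}\label{E:minimal}
\|z\|=\max|z_j|\quad\text{whenever some coordinate of $z$ is zero.}
\end{equation}
For real $x$ put
\[
F(x)=\log\|(e^x,1,\dots,1)\|,\qquad\zeta(x)=e^{-F(x)}(e^x,1,\dots,1).
\]
The tori $\mathbb T_x=\{z:|z_j|=\zeta_j(x)\text{ for all }j\}$ are
disjoint subsets of $\partial\Omega$. Let $\omega_x$ be the invariant
probability measure on $\mathbb T_x$. For any multi-index $\alpha$,
\begin{equation}\label{E:monomial}
\zeta(x+t)^{2\alpha}=\zeta(x)^{2\alpha}
\exp\big(2\alpha_1t-2|\alpha|[F(x+t)-F(x)]\big).
\end{equation}
Fix an open interval $\mathcal I$ about $0$ on which every $\zeta_j(x)$
is less than $1$. Let $G$ be the set of $x\in\mathcal I$ at which there
is an expansion
\[
F(x+t)=F(x)+F'(x)t+\tfrac12\kappa(x)t^2+o(t^2).
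\]
The convex function $s\mapsto\|(s,1,\dots,1)\|$ has a second order
expansion almost everywhere, so $G$ has full measure in $\mathcal I$.

\emph{Claim 1:} Let $x\in G$. Then $\kappa(x)>0$. For integers $L>n$
there are monomials $v_L=z^\alpha/\zeta(x)^\alpha$, with
$L-n\le|\alpha|\le L$, such that as $L\to\infty$:
\begin{itemize}
\item[(i)] $\|v_L\|_\infty\to1$;
\item[(ii)] for each Laurent polynomial $R$, the product $Rv_L$ is
eventually a polynomial, and it tends to $0$ uniformly on
$\overline\Omega$ outside any neighborhood of $\mathbb T_x$;
\item[(iii)] if $\sqrt{L\kappa(x)}\,t_L\to y$, then
$|v_L(\zeta(x+t_L))|^2\to e^{-y^2}$.
\end{itemize}

Fix $0<\epsilon<1/6$ and take $Y$, $\beta_y$ and $\Phi$ from
Lemma~\ref{L:exp}. Put
\[
\Delta=\epsilon+\sum_{\beta_y>0}\beta_ye^{y^2}>\frac12,\qquad
\theta=1-\frac{3\epsilon}\Delta\in(0,1).
\]
By (\ref{E:beta}),
\begin{equation}\label{E:survive}
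\frac1\Delta\sum_{\beta_y<0}|\beta_y|(e^{y^2}-1)
>\frac{(\Delta-2\epsilon)-\epsilon}\Delta=\theta .
\end{equation}
For a polynomial $P$ write $r_P(x)=\int(1-|P|^2)\,d\omega_x$.

\emph{Claim 2:} For each $l\ge0$ there are a polynomial $P$, an integer
$N\ge\deg P$, and a chain $\lambda$ with
$\lambda_N=\sum_ic_i\omega_{x_i}$ (a finite sum, with $c_i>0$ and
distinct $x_i\in G$), such that
\begin{equation}\label{E:induct}
\|P\|_\infty<1,\qquad\sum_ic_i\,r_P(x_i)^2\ge\theta^l,\qquad
\|P\|_\lambda^2\ge\frac{1-\theta^l}{54\epsilon}.
\end{equation}

Letting $l\to\infty$ and using Lemma~\ref{L:chain}, we get
$\mathcal C(V)^2\ge1/(54\epsilon)$. As $\epsilon$ is arbitrarily small,
it only remains to prove the claims.

\emph{Proof of Claim 1:} Write $\zeta=\zeta(x)$. Let $\sum a_jz_j$ be a
functional of norm one taking the value $1$ at $\zeta$, and set
$\gamma_j=|a_j|\zeta_j$. Since the norm is absolute,
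\begin{equation}\label{E:support}
\sum\gamma_j=1,\qquad\sum\gamma_j\frac{|z_j|}{\zeta_j}\le\|z\|
\quad(z\in\mathbb C^n).
\end{equation}
Every $\gamma_j$ is positive. Indeed, if $\gamma_j=0$, then replacing
$\zeta_j$ by $0$ gives a vector of norm at least $1$ by
(\ref{E:support}), and of norm less than $1$ by (\ref{E:minimal}).
Applying (\ref{E:support}) to $(e^t\zeta_1,\zeta_2,\dots,\zeta_n)$ gives
\[
F(x+t)-F(x)\ge\log(1-\gamma_1+\gamma_1e^t)
=\gamma_1t+\tfrac12\gamma_1(1-\gamma_1)t^2+O(t^3).
\]
Hence $F'(x)=\gamma_1$ and $\kappa(x)\ge\gamma_1(1-\gamma_1)>0$.

Let $\Pi(z)=\prod(|z_j|/\zeta_j)^{\gamma_j}$. By (\ref{E:support}) and
the arithmetic-geometric mean inequality, $\Pi\le1$ on
$\overline\Omega$, with equality only on $\mathbb T_x$. Take
$\alpha_j=\lceil(L-n)\gamma_j\rceil$. Then $|v_L|=1$ on $\mathbb T_x$,
and
\[
|v_L(z)|\le\Pi(z)^{L-n}\prod_j\max(1,|z_j|/\zeta_j).
\]
The last product is continuous and equals $1$ on $\mathbb T_x$, which
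proves (i). The same estimate proves (ii), because every $\alpha_j$
tends to infinity and $|R|\Pi^{L_0}$ is bounded on $\overline\Omega$
(off the coordinate hyperplanes) for a suitable fixed $L_0$. Finally,
(\ref{E:monomial}) gives
\[
\log|v_L(\zeta(x+t_L))|^2
=2(\alpha_1-|\alpha|\gamma_1)t_L-|\alpha|\kappa(x)t_L^2+o(1).
\]
Since $\alpha_1-|\alpha|\gamma_1$ is bounded, (iii) follows.

\emph{Proof of Claim 2:} For $l=0$ take $P=0$, $N=0$, and
$\lambda_k=\omega_x$ for all $k$, with any $x\in G$. Suppose
$P,N,\lambda$ satisfy (\ref{E:induct}). The new data will depend on a
large integer $L$, and all limits below are taken as $L\to\infty$.
Write $r_i=r_P(x_i)$, and let $v_i$ be the monomial $v_L$ attached to
$x_i$ by Claim 1.

We first extend the chain. Since $G$ has full measure and $Y$ is
finite, we can choose $h_i>0$ so that $L\kappa(x_i)h_i^2\to1$ and all
the points $x_{i,y}=x_i+yh_i$, $y\in Y$, lie in $G$. These points are
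distinct for large $L$. Put
\[
w_{i,y}=\exp\big(2L[F(x_{i,y})-F(x_i)-F'(x_i)yh_i]\big).
\]
Then $w_{i,y}\to e^{y^2}$ and $w_{i,0}=1$. Define
\[
\nu=\sum_i\frac{c_i}\Delta\sum_{\beta_y>0}\beta_yw_{i,y}\,\omega_{x_{i,y}},
\qquad
\mu=\sum_i\frac{c_i}\Delta\sum_{\beta_y<0}|\beta_y|w_{i,y}\,\omega_{x_{i,y}}.
\]
Both are nonzero, by (\ref{E:beta}) and (\ref{E:survive}). Let
$\tilde\lambda_k$ equal $\lambda_k$ for $k\le N$, $\nu$ for
$N<k\le L$, and $\mu$ for $k>L$. We must check (\ref{E:chain}) at $k=N$
and $k=L$. At $k=N$ it holds for large $L$, since
$\nu\to(1-\epsilon/\Delta)\lambda_N$ in the weak-$*$ topology. If
$|\alpha|=L$, then (\ref{E:monomial}) gives the exact identity
\[
\int|z^\alpha|^2\,d(\nu-\mu)
=\sum_i\frac{c_i}\Delta\,\zeta(x_i)^{2\alpha}\,
\Phi\big((\alpha_1-LF'(x_i))h_i\big),
\]
and the right side is nonnegative. So $\tilde\lambda$ is a chain.

Next we correct the polynomial. Substituting $\zeta_j(x_i)^2/z_j$ for
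$\overline{z_j}$ produces a Laurent polynomial $R_i$ which equals
$1-|P|^2$ on $\mathbb T_{x_i}$. It does not depend on $L$, and its
constant term is $r_i$. Put
\[
\tilde P=P+\frac13\sum_iR_iv_i .
\]
For large $L$ this is a polynomial, and all the added monomials have
degree greater than $N$. Let $\tilde N=\max(L+1,\deg\tilde P)$, so that
$\tilde\lambda_{\tilde N}=\mu$. We verify the three inequalities of
(\ref{E:induct}) for $l+1$.

By (i) and (ii), $(R_i-(1-|P|^2))v_i\to0$ uniformly on
$\overline\Omega$. As the tori $\mathbb T_{x_i}$ are disjoint, we also
have $\sum_i|v_i|\le1+o(1)$ there. The first inequality follows, since
\[
\limsup\|\tilde P\|_\infty
\le\max_{\overline\Omega}\big(|P|+\tfrac13(1-|P|^2)\big)<1 .
\]

On $\mathbb T_{x_{i,y}}$ we have $\tilde P=P+\frac13R_iv_i+o(1)$
uniformly. The first two terms are orthogonal in
$L^2(\omega_{x_{i,y}})$, as they share no monomial. By (iii),
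\[
\lim r_{\tilde P}(x_{i,y})
=r_i-\frac{e^{-y^2}}9\int(1-|P|^2)^2\,d\omega_{x_i}
\ge r_i\Big(1-\frac{e^{-y^2}}9\Big).
\]
The square of the right side is at least $r_i^2(1-e^{-y^2})$. Using
(\ref{E:survive}), we obtain
\[
\lim\sum_i\frac{c_i}\Delta\sum_{\beta_y<0}|\beta_y|w_{i,y}\,
r_{\tilde P}(x_{i,y})^2>\theta\sum_ic_ir_i^2\ge\theta^{l+1},
\]
which gives the second inequality for large $L$.

Let $Q$ be the part of $\tilde P$ in degrees $N+1,\dots,L$. Then
\[
\|\tilde P\|_{\tilde\lambda}^2\ge\|P\|_\lambda^2+\int|Q|^2\,d\nu .
\]
We have $Q=\frac13\sum_iR_i^\flat v_i$, where $R_i^\flat$ is the sum of
some of the terms of $R_i$. The constant term is among them, because
$\deg v_i\le L$. There are only finitely many possibilities for
$R_i^\flat$, so (ii) gives $Q=\frac13R_i^\flat v_i+o(1)$ on
$\mathbb T_{x_i}$. Thus $\int|Q|^2\,d\omega_{x_i}\ge r_i^2/9-o(1)$.
Keeping only the terms of $\nu$ with $y=0$,
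\[
\liminf\int|Q|^2\,d\nu\ge\frac{\beta_0}{9\Delta}\sum_ic_ir_i^2
>\frac{\theta^l}{18\Delta}=\frac{\theta^l-\theta^{l+1}}{54\epsilon}.
\]
So the third inequality also holds for large $L$, and the induction is
complete.
\end{proof}

\section{Examples}\label{S:examples}
\subsection{The polydisk}
Taking the direct sum over $M$ of the triples in
Proposition~\ref{P:tridisk} gives the following.

\begin{cor}
There are three commuting contractions $T$ on a separable Hilbert space
with $\sup\{\|p(T)\|:\|p\|_{\mathbb D^3}\le1\}=\infty$.
\end{cor}

We may also homogenize $p_M$ with a fourth variable, which does not
change its supremum norm, and take $T_4=I$. Hence Hartz's uniform bound
for homogeneous polynomials in three variables has no analog in four.

In \cite[Section 5]{jury} it is asked whether, for $n\ge3$, any two of
\[
UC(MAX(\ell^1_n)),\quad UC(MIN(\ell^1_n)),\quad
MAXA(\mathcal A(\mathbb D^n)),\quad\mathcal A(\mathbb D^n)
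\]
are completely boundedly isomorphic. As Banach algebras the last two
are both the polydisk algebra. By Theorem~\ref{T:main}, neither of the
first two is even boundedly isomorphic to either of the last two. This
settles four of the six pairs; we leave the other two open.

\begin{ques}
For $n=3$, where between $\sqrt{\log N}$ and $\log N$ does $C_E(N)$ lie?
\end{ques}

\subsection{The balls of $\ell^p_n$}
For $1\le p<\infty$ and $n\ge2$, Proposition~\ref{P:curved} gives
$\mathcal C(\ell^p_n)=\infty$. With $p=2$ this answers
\cite[Question 5.3]{jury}: the minimal norm on $\mathbb B^n$ is not
equal, nor even equivalent, to the supremum norm.

For $V=\ell^2_2$ the tuples in the proof are the two-variable weighted
shifts of Lemma~\ref{L:chain}. Taking the $A_j$ in (\ref{E:adm}) to be
the matrix units of a row, and then of a column, shows that they are
doubly contractive. So the failure found in \cite{km} persists with
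every constant:

\begin{cor}
For each $C>0$ there are a doubly contractive two-variable weighted
shift $S$ and a polynomial $p$ with $\|p(S)\|>C\|p\|_{\mathbb B^2}$.
\end{cor}

\section{Further results}\label{S:further}
In this section the norm need not be absolute. Let
$\mathcal A(\Omega)$ be the uniform closure of the polynomials on
$\overline\Omega$. The failure of b) can always be seen in a single
function.

\begin{cor}
If $\mathcal C(V)=\infty$, there is $f\in\mathcal A(\Omega)$ such that
no nonzero multiple of $f$ has a factorization 1) or a realization 2),
for any operator space structure over $V$.
\end{cor}
\begin{proof}
Consider the tuples $rS$, with $S$ commuting and admissible and
$0<r<1$. Their Taylor spectra lie in $\Omega$, so each map
$f\mapsto f(rS)$ is bounded on $\mathcal A(\Omega)$. The norms of these
maps are unbounded, and the uniform boundedness principle gives $f$
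with $\sup\|f(rS)\|=\infty$. On the other hand, by
\cite[Theorem 6.1]{jury}, a holomorphic function with either
representation is contractive on every commuting tuple whose associated
map has completely bounded norm less than $1$ on $E^*$. This includes
every $rS$.
\end{proof}

By Lemma~\ref{L:basic}(ii), $\mathcal C(V)=\infty$ whenever $V$
contains a contractively complemented copy of $\ell^2_2$. This covers
every unitarily invariant norm on the $k\times l$ matrices with
$kl\ge2$. The tridisk example gives much more.

\begin{thm}
Let $n\ge3$. The norms on $\mathbb C^n$ with $\mathcal C(V)=\infty$
form a dense $G_\delta$ set, in the topology of uniform convergence on
bounded sets.
\end{thm}
\begin{proof}
If $S$ is admissible for $V$ and $0<r<1$, then $rS$ is admissible for
all nearby norms. Also $\|p\|_\infty$ depends continuously on the norm.
So each set $\{\mathcal C(V)>k\}$ is open, and their intersection is a
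$G_\delta$.

For density, start with any norm $\|\cdot\|_0$, a unit vector $\xi$,
and a functional $\varphi$ of norm one with $\varphi(\xi)=1$. Let
$\varphi_1=0$, and let $\varphi_2,\varphi_3$ be independent functionals
vanishing at $\xi$. For $\epsilon>0$ the functionals
$\ell_j=(1+\epsilon)\varphi+\epsilon\varphi_j$ are independent, and
\[
\|z\|=\max\{\|z\|_0,|\ell_1(z)|,|\ell_2(z)|,|\ell_3(z)|\}
\]
tends to $\|z\|_0$ as $\epsilon\to0$. We show that this norm has
$\mathcal C(V)=\infty$.

Put $\zeta=\xi/(1+\epsilon)$, so that $\ell_j(\zeta)=1$ and
$\|\zeta\|_0<1$. Choose vectors $b_j$ with $\ell_i(b_j)=\delta_{ij}$.
For $\tau\ge3$ large enough, the three circles
$\{\zeta+3\tau^{-1}(u-1)b_j:|u|=1\}$ lie in $\overline\Omega$. Apply
Lemma~\ref{L:corner} in three variables, with this $\tau$, to $p_M/8$
and the triple of Proposition~\ref{P:tridisk}, obtaining $R$, $S$ and
$q$. Each $n$-tuple $\zeta I+3\tau^{-1}b_j(R_j-I)$ is admissible, as
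one sees by dilating $R_j$ to a unitary. Their average $S'$ is
therefore a commuting admissible tuple, and $\ell_j(S')=S_j$. The
polynomial $q(\ell_1,\ell_2,\ell_3)$ is bounded by $7$ on $\Omega$, and
its value at $S'$ has norm at least $\sqrt M/16-1$. Let $M\to\infty$.
\end{proof}

\begin{ques}
Is $\mathcal C(V)=\infty$ for every $V$ of dimension at least three?
\end{ques}

\begin{thebibliography}{99}
\bibitem{aleks} A. B. Aleksandrov, \emph{The existence of inner
functions in a ball}, Mat. Sb. 118 (1982), 147--163.
\bibitem{at} C.-G. Ambrozie and D. Timotin, \emph{A von Neumann type
inequality for certain domains in $\mathbb C^n$}, Proc. Amer. Math.
Soc. 131 (2003), 859--869.
\bibitem{arv} W. Arveson, \emph{Subalgebras of $C^*$-algebras III:
Multivariable operator theory}, Acta Math. 181 (1998), 159--228.
\bibitem{bb} J. A. Ball and V. Bolotnikov, \emph{Realization and
interpolation for Schur--Agler-class functions on domains with matrix
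polynomial defining function in $\mathbb C^n$}, J. Funct. Anal. 213
(2004), 45--87.
\bibitem{bmv} J. A. Ball, G. Marx and V. Vinnikov, \emph{Interpolation
and transfer-function realization for the noncommutative Schur--Agler
class}, arXiv:1602.00762.
\bibitem{cd} M. J. Crabb and A. M. Davie, \emph{von Neumann's
inequality for Hilbert space operators}, Bull. London Math. Soc. 7
(1975), 49--50.
\bibitem{ddss} K. R. Davidson, A. Dor-On, O. M. Shalit and B. Solel,
\emph{Dilations, inclusions of matrix convex sets, and completely
positive maps}, Int. Math. Res. Not. (2017), 4069--4130.
\bibitem{dgk} S. Dey, R. Gupta and S. Kumar, \emph{von Neumann
inequality for a class of doubly contractive weighted shifts},
arXiv:2604.06978.
\bibitem{dixon} P. G. Dixon, \emph{The von Neumann inequality for
polynomials of degree greater than two}, J. London Math. Soc. (2) 14
(1976), 369--375.
\bibitem{hardy} G. H. Hardy, \emph{A theorem concerning Fourier
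transforms}, J. London Math. Soc. 8 (1933), 227--231.
\bibitem{hartz} M. Hartz, \emph{On von Neumann's inequality on the
polydisc}, Math. Ann. 391 (2025), 5235--5264.
\bibitem{hw} M. Hartz and Y. Wang, \emph{On the Schur--Agler norm},
arXiv:2602.14047.
\bibitem{jury} M. T. Jury, \emph{Universal commutative operator
algebras and transfer function realizations of polynomials},
arXiv:1009.6219.
\bibitem{km} S. Kumar and M. K. Mal, \emph{Spherical dilations and von
Neumann's inequality for multi-variable weighted shifts},
arXiv:2612.04151.
\bibitem{low} E. L{\o}w, \emph{A construction of inner functions on the
unit ball in $\mathbb C^p$}, Invent. Math. 67 (1982), 223--229.
\bibitem{paulsen} V. Paulsen, \emph{Completely bounded maps and
operator algebras}, Cambridge University Press, 2002.
\bibitem{pisier} G. Pisier, \emph{Similarity problems and completely
bounded maps}, 2nd ed., Lecture Notes in Math. 1618, Springer, 2001.
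\bibitem{var} N. Th. Varopoulos, \emph{On an inequality of von Neumann
and an application of the metric theory of tensor products to operators
theory}, J. Funct. Anal. 16 (1974), 83--100.
\end{thebibliography}
\end{document}
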